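# Sharp and uniform stability of Ricci-flat metrics under the Ricci flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** Šešum proved that the Ricci flow converges exponentially near a closed, linearly stable, integrable Ricci-flat metric, and applied this to K3 surfaces. We strengthen her theorem in two ways. In every dimension we show that its hypotheses are necessary: they hold if and only if all nearby flows converge at rate $o(1/t)$. On K3 we replace her unspecified neighbourhood by a scale-invariant pinching condition with a universal constant. In particular, every metric on a homotopy K3 with $\operatorname{diam}^2|\mathrm{Ric}|\le\varepsilon$ flows to a hyperkähler metric. No bound on the full curvature, injectivity radius or volume is assumed.

## 1. Introduction

Metrics are smooth, manifolds are connected, and the Ricci flow is $\partial_tg=-2\,\mathrm{Ric}$. A closed Ricci-flat metric $g_0$ is *linearly stable* if its Lichnerowicz Laplacian satisfies $\Delta_L\le0$. It is *integrable* if every infinitesimal Ricci-flat deformation is tangent to a curve of Ricci-flat metrics.

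### Previous results

Extending [GIK], Šešum [Se] proved that dynamical stability implies linear stability. She also proved that if $g_0$ is linearly stable and integrable, then all nearby flows converge exponentially to Ricci-flat metrics. Her application was to K3. The main later results are these.

* Haslhofer [Has] and Stolarski–Waldron [SW] gave other proofs in the integrable case.
* Haslhofer–Müller [HM] proved, without integrability, that stability modulo diffeomorphisms is equivalent to $g_0$ being a local maximizer of Perelman's functional $\lambda$. Their result does not decide whether integrability is needed for exponential convergence.
* B. Wang [W, Cor. 7.3] enlarged the neighbourhood to a Gromov–Hausdorff neighbourhood, among metrics with a lower Ricci bound.

All these neighbourhoods depend on $g_0$. Ricci-flat metrics on K3 can degenerate to orbifolds and can collapse, and these results give no uniform neighbourhood along such degenerations.

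For Kähler initial metrics on K3, convergence is due to Cao [C]. Kapovitch–Lott [KL] showed that a *noncollapsed* almost Ricci-flat spin 4-manifold with nonzero signature is diffeomorphic to K3. A recent preprint [O1] proves that four-dimensional Ricci flows with bounded scalar curvature have no finite-time singularities. That statement does not exclude degeneration as $t\to\infty$, and we do not use it.

### New results

**Theorem A.** *For a Ricci-flat metric $g_0$ on a closed manifold of any dimension, the following are equivalent.*

1. *$g_0$ is linearly stable and integrable.*
2. *Every Ricci flow starting in some $C^\infty$-neighbourhood of $g_0$ is immortal and converges exponentially in every $C^m$.*
3. *Every Ricci flow starting in some $C^\infty$-neighbourhood of $g_0$ is immortal and has a limit metric $g_\infty$ with $\|g(t)-g_\infty\|_{C^m}=o(1/t)$ for every $m$.*

*In (2) and (3), rates and constants may depend on the flow.*

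The implication (1)⇒(2) is Šešum's. What is new is that (2) or (3) forces integrability. To my knowledge no non-integrable closed Ricci-flat metric is known; Theorem A shows that her conclusion would fail at any such metric.

Say that a closed oriented 4-manifold is *of K3 type* if $b_1=0$, $b^+=3$ and $b^-=19$. Write $\|\cdot\|_p$ for the $L^p$ norm of the probability measure $d\mu=dV/\mathrm{Vol}$. Let $\mathcal S(g)$ be the least constant such that
$$\|u-\bar u\|_4^2\le\mathcal S(g)\,\|\nabla u\|_2^2\qquad\text{for all }u,\quad\text{where }\bar u=\int u\,d\mu .$$
It scales like length squared. Let $\mathrm{Ric}^\circ$ be the trace-free Ricci tensor.

**Theorem B.** *There are universal constants $\varepsilon,c>0$ with the following property. Let $M$ be of K3 type, and let $g$ satisfy*
$$\mathcal S(g)\,\|\mathrm{Ric}^\circ_g\|_2\le\varepsilon .$$
*Then the Ricci flow starting at $g$ is immortal and converges to a smooth hyperkähler metric $g_\infty$ on $M$, with*
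$$\|g(t)-g_\infty\|_{C^m}\le C(g,m)\,e^{-ct/\mathcal S(g)}\qquad\text{for every }m.$$
*In particular, $M$ is diffeomorphic to the K3 surface.*

**Corollary C.**

1. *For each $\Lambda\ge1$ there is $\varepsilon(\Lambda)>0$ such that the following holds for every Ricci-flat metric $g_0$ on K3. If $\Lambda^{-1}g_0\le g\le\Lambda g_0$ and $\operatorname{diam}(g_0)^2\|\nabla^2g\|_2\le\varepsilon(\Lambda)$, with derivatives and norm taken in $g_0$, then the Ricci flow of $g$ converges exponentially to a hyperkähler metric.*
2. *There is a universal $\varepsilon'>0$ such that, if $M$ is finitely covered by a manifold of K3 type and $\operatorname{diam}(g)^2\sup|\mathrm{Ric}_g|\le\varepsilon'$, then the Ricci flow of $g$ converges exponentially to a Ricci-flat metric.*

Part (2) applies to every known closed non-flat Ricci-flat 4-manifold. Some topological hypothesis is needed, as non-toral nilmanifolds show.

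Part (2) also shows that exotic K3 surfaces carry no almost Ricci-flat metrics, collapsed or not. This topological consequence would also follow from Lemma 2(b) and the recently announced solution of Donaldson's hypersymplectic conjecture [O2].

### Method

Theorem A rests on a degree argument that produces slowly converging flows. For slow solutions in other problems, see [AS, CCR].

For Theorem B we evolve an orthonormal frame of $\Lambda^+$ along with the metric, a coupling of the kind studied in [FS]. It yields differential inequalities that do not contain the uncontrolled curvature $W^-$. Curvature can then concentrate only in hyperkähler ALE bubbles, whose size is measured by a period.

Fine–Yao [FY] excluded such bubbles for the hypersymplectic flow, where the periods are constant. Under the Ricci flow the periods move. We prove an Osgood-type bound on their speed, which prevents bubbles from shrinking to points in finite or infinite time.

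## 2. Proof of Theorem A

Only (3)⇒(1) needs proof. Along a Ricci flow, $\lambda'\ge\frac2n\lambda^2$ [P], so immortal flows have $\lambda\le0$. Thus (3) makes $g_0$ a local maximizer of $\lambda$ in $C^{k,\alpha}$ for some $k\ge6$. By the second variation formula, $g_0$ is linearly stable.

In this section $\|\cdot\|$ is the $C^{k,\alpha}$ norm.

**Proposition 1.** *Let $g_0$ be a non-integrable Ricci-flat local maximizer of $\lambda$. Every $C^\infty$-neighbourhood of $g_0$ contains a metric whose Ricci flow converges to $g_0$ modulo diffeomorphisms, but satisfies*
$$\|\varphi^*g(t)-g_0\|\ge \frac{c}{1+t}$$
*for some $c>0$, all $t$ and all diffeomorphisms $\varphi$.*

A limit of such a flow is isometric to $g_0$, so the flow violates (3). Hence the proposition implies Theorem A.

*Proof.* Let $\mathcal K=\ker\Delta_L$, with $L^2$ norm $|\cdot|$ and orthogonal projection $\Pi$. Elements of $\mathcal K$ are divergence-free. We use two known results.

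*The slice.* For small $\|h\|$, the implicit function theorem gives a vector field $Y$, continuous in $h$ and with $\|Y\|_{C^{3,\alpha}}\le C\|h\|$, such that $\tilde h=(\exp Y)^*(g_0+h)-g_0$ is divergence-free. Put $z(h)=\Pi\tilde h$. Since $\tilde h=h+\mathcal L_Yg_0+O(\|h\|^2)$ in $C^0$,
$$|z(h)-\Pi h|\le C\|h\|^2.\tag{2.1}$$
By Ebin's slice theorem [E], isometric metrics in the slice differ by an isometry of $g_0$. So $|z(h)|$ depends only on the isometry class of $g_0+h$. By Koiso's theorem [Be, 12.49], the values of $z$ at Ricci-flat metrics form a real analytic set $Z\subset\mathcal K$ near $0$, and $g_0$ is integrable if $Z$ is a neighbourhood of $0$.

*Lyapunov stability* [HM, dynamical stability theorem and its proof]. Let $g_1$ be a Ricci-flat local maximizer of $\lambda$, and let $\mathcal U$ be a $C^{k,\alpha}$-neighbourhood of $g_1$. Every Ricci flow starting close enough to $g_1$ is immortal, and each of its time slices is isometric to a metric in $\mathcal U$.

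**Step 1: an invariant cone.** For $x\in\mathcal K$ with $|x|=s$, let $g_0+h_x(t)$ be the Ricci–DeTurck flow with background $g_0$ and $h_x(0)=x$. Its time slices are isometric to those of the Ricci flow. We claim that for $s\ll\rho\ll1$ it is immortal and
$$\|h_x(t)\|\le C_1|\Pi h_x(t)|,\qquad \frac{c(s)}{1+t}\le|\Pi h_x(t)|\le\rho,\tag{2.2}$$
with $C_1$ independent of $s$ and $\rho$.

Choose $L$ so that $e^{L\Delta_L}$ has $C^{k,\alpha}$ operator norm at most $\frac14$ on $\ker\Pi$. By Schauder theory, if $\|h(t)\|$ is small, the solution exists on $[t,t+L]$ and
$$\|h(t+\tau)-e^{\tau\Delta_L}h(t)\|\le C\|h(t)\|^2\qquad(0\le\tau\le L).$$

Suppose that $\|(1-\Pi)h\|\le|\Pi h|\le\rho$ at time $jL$, as holds for $j=0$. Put $y_j=|\Pi h(jL)|$. On $[jL,(j+1)L]$ the estimate gives
$$|\Pi h(t)-\Pi h(jL)|\le Cy_j^2,\qquad \|h(t)\|\le C_1|\Pi h(t)|.$$
It also gives $\|(1-\Pi)h\|\le|\Pi h|$ at time $(j+1)L$. By (2.1), $|\Pi h|\le2|z(h)|$ on this interval. Lyapunov stability gives $|z(h)|\le\rho/2$ when $s$ is small, independently of $j$. So the induction continues.

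Finally, $y_{j+1}\ge y_j-Cy_j^2$ gives $1/y_{j+1}\le1/y_j+2C$. This proves (2.2).

**Step 2: limit points.** If $|x_j|=s$ and $t_j\to\infty$, parabolic regularity gives a smooth subsequential limit $h_*$ of $h_{x_j}(t_j)$. Since $\lambda\ge\min R\ge-n/(2t)$ along the flow, $\lambda(g_0+h_*)=0$. So $g_0+h_*$ is itself a local maximizer of $\lambda$, and hence is Ricci-flat.

**Step 3: a degree argument.** By non-integrability, a nonzero analytic function vanishes on $Z$. Choose a unit vector $\xi\in\mathcal K$ at which its lowest homogeneous part is nonzero. For a fixed constant $C$ and small $\rho$, the set $Z$ then contains no point within $Cr^2$ of $r\xi$, for $0<r\le\rho$.

By (2.2), the maps $x\mapsto\Pi h_x(t)/|\Pi h_x(t)|$ on the sphere $\{|x|=s\}$ are homotopic to $x/s$. They are therefore onto the unit sphere. Choose $x_j$ with $\Pi h_{x_j}(j)\in\mathbb R_+\xi$, and pass to a subsequence with $x_j\to x$ and $h_{x_j}(j)\to h_*$.

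Then $\Pi h_*=r\xi$ with $0\le r\le\rho$, and $\|h_*\|\le C_1r$. By Step 2 and (2.1), $z(h_*)=r\xi+O(r^2)$ lies in $Z$. Hence $r=0$ and $h_*=0$.

Let $g_1=g_0+h_1$ be a limit point of $g_0+h_x(t)$ as $t\to\infty$. By Step 2, Lyapunov stability applies at $g_1$. Fix a neighbourhood $\mathcal U$ of $g_1$. By continuous dependence on initial data there is $t_0$ such that, for $t\ge t_0$, the flows from $x$ and from $x_j$ ($j$ large) lie in $\mathcal U$ modulo diffeomorphisms.

Taking $t=j$ and shrinking $\mathcal U$ gives $|z(h_1)|=0$. It then gives $|z(h_x(t))|\to0$. By (2.1) and (2.2), $h_x(t)\to0$.

On the other hand, $|z(h_x(t))|\ge c(s)/(2+2t)$. Since $|z|$ is an isometry invariant and $|z(h)|\le C\|h\|$, the stated lower bound follows. ∎

## 3. An almost parallel frame of $\Lambda^+$

From now on $M$ is of K3 type. Write $\Delta=-\nabla^*\nabla$, write $\Delta_H\ge0$ for the Hodge Laplacian, and let $\mathcal H^+$ be the three-dimensional space of self-dual harmonic forms. The symbol $*$ denotes a universal contraction.

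The restriction of the curvature operator to $\Lambda^+$ is $A+B$. Here $A=W^++R/12$ maps to $\Lambda^+$, while $B$ maps to $\Lambda^-$ and is equivalent to $\mathrm{Ric}^\circ$. Under $\mathfrak{so}(\Lambda^+)\cong\Lambda^+$, the curvature $F$ of the bundle $\Lambda^+$ is a constant multiple of $A+B$. In particular $|\mathrm{Ric}|\le C|F|$.

Since $M$ has Euler characteristic $24$ and signature $-16$, the Gauss–Bonnet and signature formulas give
$$\|A\|_2=\|B\|_2,\qquad\int|W^-|^2dV=\int|W^+|^2dV+192\pi^2.\tag{3.1}$$
The Weitzenböck formulas are
$$\Delta_H\omega=\nabla^*\nabla\omega+A*\omega\ \text{ on }\Omega^+,\qquad \Delta_H=dd^*+2d^*d^+=\nabla^*\nabla+\mathrm{Ric}\ \text{ on }\Omega^1.\tag{3.2}$$

Let $\lambda_1$ be the first nonzero eigenvalue on functions, and consider the condition
$$\|u\|_4^2\le S\big(\|\nabla u\|_2^2+\|u\|_2^2\big)\ \text{ for all }u,\qquad\lambda_1\ge\tfrac12.\tag{H}$$
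By Kato's inequality, the Sobolev inequality also holds for tensors.

An orthonormal frame of $\Lambda^+$ is a bundle isometry $\sigma:M\times\mathbb R^3\to\Lambda^+$. Its connection form is $a=\sigma^{-1}\nabla\sigma\in\Omega^1(\mathfrak{so}(3))$, and $\sigma^{-1}F\sigma=da+a\wedge a$.

**Lemma 2.** *Assume (H), and that $E=\|F\|_2$ is sufficiently small in terms of $S$. Then, with constants depending only on $S$:*

*(a) The nonzero eigenvalues of $\Delta_H$ on $\Omega^+$ are at least $c>0$, and $\|\alpha\|_4\le C\|\nabla\alpha\|_2$ for all 1-forms $\alpha$.*

*(b) Every $\omega\in\mathcal H^+$ with $\|\omega\|_2=1$ is nowhere zero and satisfies $\int|\omega|^{-8}d\mu\le C$.*

*(c) There is a smooth orthonormal frame with $\|a\|_4^2\le CE$.*

*Proof.* (a) Let $\omega$ have unit $L^2$ norm and lie in the span of the self-dual eigenforms with eigenvalues at most $\nu\le1$. By (3.2),
$$\|\nabla\omega\|_2^2\le\nu+CE\|\omega\|_4^2,$$
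so (H) gives $\|\nabla\omega\|_2^2\le C(\nu+E)$. The Poincaré inequality for $|\omega|$ then gives $\||\omega|^2-1\|_1\le C(\nu+E)^{1/2}$. By polarization, the pointwise Gram matrix $Q$ of at most four $L^2$-orthonormal such forms satisfies
$$\|Q-I\|_1\le C(\nu+E)^{1/2}.\tag{3.3}$$
For four forms, $Q$ is singular everywhere, because $\Lambda^+$ has rank three. This contradicts (3.3) when $\nu$ and $E$ are small. Since $b^+=3$, the spectral gap follows.

As $b_1=0$, a nonzero eigenform $\alpha\in\Omega^1$ has $d^*\alpha\ne0$ or $d^+\alpha\ne0$. These are eigenforms with the same positive eigenvalue. Hence $\Delta_H\ge c$ on $\Omega^1$, and (3.2) gives
$$c\|\alpha\|_2^2\le\|\nabla\alpha\|_2^2+CE\|\alpha\|_4^2.$$
Together with (H), this proves (a).

(b) Regard an orthonormal basis of $\mathcal H^+$ as a section $\Omega$ of $\mathrm{Hom}(\mathbb R^3,\Lambda^+)$, so that $Q=\Omega^*\Omega$. Taking $\nu=0$ above gives $\|\nabla\Omega\|_2^2\le CE$. Also, the set $\mathcal B$ where $Q$ has an eigenvalue below $\frac12$ satisfies $\mu(\mathcal B)\le CE^{1/2}$.

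For $\delta>0$ put
$$P=(Q+\delta^2I)^{-1},\qquad\langle U,V\rangle_P=\operatorname{tr}(UPV^*),\qquad v=|\nabla\Omega|_P.$$
The operator norm of $\Omega P^{1/2}$ is at most $1$. Therefore
$$|P^{-1/2}(\nabla P)P^{-1/2}|\le2v,\qquad|\Delta\Omega|_P+|F\Omega|_P\le C|F|,\qquad|\nabla v|\le|\nabla^2\Omega|_P+v^2.$$

Consider the vector field
$$Y_i=\langle\nabla_j\nabla_i\Omega,\nabla_j\Omega\rangle_P-\langle\Delta\Omega,\nabla_i\Omega\rangle_P.$$
The contracted commutator $[\nabla_i,\nabla_j]\nabla_i\Omega$ involves only $F$ and $\mathrm{Ric}$. Hence
$$\operatorname{div}Y=|\nabla^2\Omega|_P^2+O\big(|F|^2+|F|v^2+v^2|\nabla^2\Omega|_P\big).$$
Integrating gives $\int|\nabla^2\Omega|_P^2\,d\mu\le C(E^2+y^2)$, where $y=\|v\|_4^2$.

Off $\mathcal B$ we have $v^2\le2|\nabla\Omega|^2$, so $\|v\|_2^2\le CE+CE^{1/4}y$. Applying (H) to $v$ now yields
$$y\le C_1(E+y^2),$$
with $C_1$ independent of $\delta$. The quantity $y$ is continuous in $\delta$ and tends to $0$ as $\delta\to\infty$. If $4C_1^2E<1$, it follows that
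$$\|v\|_4^2\le2C_1E\qquad\text{for all }\delta>0.\tag{3.4}$$

Let $\omega=\Omega\xi$ with $|\xi|=1$, and put $f=(|\omega|^2+\delta^2)^{-1}$. Then $|\nabla\omega|\le v|P^{-1/2}\xi|=vf^{-1/2}$, so $|\nabla f|\le2vf$. Also $f\le2$ off $\mathcal B$. Thus
$$\|f\|_4^2\le S\big(4\|v\|_4^2\|f\|_4^2+4+\mu(\mathcal B)^{1/2}\|f\|_4^2\big),$$
and $\|f\|_4\le C$. Letting $\delta\to0$ gives the integral bound. A smooth form with a zero cannot satisfy it.

(c) By (b), $\Omega$ is invertible everywhere, and (3.4) gives $\|(\nabla\Omega)\Omega^{-1}\|_4^2\le CE$. By Gram–Schmidt, write $\Omega=\sigma G$ with $\sigma$ orthonormal and $G$ upper triangular. Then
$$\sigma^{-1}(\nabla\Omega)\Omega^{-1}\sigma=a+(dG)G^{-1}.$$
Since $a$ is skew and $(dG)G^{-1}$ is upper triangular, $|a|\le\sqrt2\,|(\nabla\Omega)\Omega^{-1}|$. ∎

## 4. Estimates independent of $W^-$

Let $g$ be as in Theorem B, scaled so that $\mathcal S(g)=1$. Then $\lambda_1\ge1$, (H) holds with $S=2$, and $\|F\|_2\le C\varepsilon$ by (3.1). Let $g(t)$, $0\le t<T$, be the maximal Ricci flow.

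**Proposition 3.** *There are universal $S,\gamma>0$ such that, if $\varepsilon$ is below a universal constant, the following hold on $[0,T)$.*

* *Condition (H) holds, and $\|F\|_2$ is small enough for Lemma 2.*
* *The volume stays within a factor $2$ of its initial value.*
* *There are orthonormal frames $\sigma(t)$ with $|A|+|a|\le C(g)e^{-\gamma t}$.*

*Proof.* **Step 1: evolving the frame.** Use Uhlenbeck's trick [Ha] to identify the bundles $\Lambda^+_{g(t)}$ with a fixed Euclidean bundle. By the variation formula for the Levi-Civita connection and the second Bianchi identity, its connection $D$ satisfies $\partial_tD_i=\nabla^pF_{pi}$.

Starting from the frame in Lemma 2(c), solve
$$\partial_t\sigma=\sigma\,\nabla^pa_p.$$
Relative to a fixed frame, this is the harmonic map heat flow into $SO(3)$ with smooth lower-order terms. It has a solution on a maximal interval $[0,T')\subset[0,T)$. If $T'<T$, then $\sup|a|$ is unbounded as $t\to T'$.

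Differentiating $a=\sigma^{-1}D\sigma$ gives
$$\begin{aligned}\partial_ta_i&=\nabla^p(\nabla_pa_i-\nabla_ia_p)+\nabla_i\nabla^pa_p+a*\nabla a+a*a*a\\&=\Delta a_i-R_i{}^pa_p+a*\nabla a+a*a*a.\end{aligned}$$
In the evolution of $|a|^2$, the Ricci term cancels against $\partial_tg^{-1}$. Hence
$$(\partial_t-\Delta)|a|^2\le-|\nabla a|^2+C|a|^4.\tag{4.1}$$

Hamilton's equation for $A$ has the form $(\partial_t-\Delta)A=A*A+B*B$ [Ha]. So, weakly,
$$(\partial_t-\Delta)|A|\le C|F|^2\le C_2(|\nabla a|^2+|a|^4),$$
with $C_2\ge1$ universal. Put $w=|A|+C_2|a|^2$. Then
$$(\partial_t-\Delta)w\le Cw^2,\qquad\|w(0)\|_2\le C\varepsilon.\tag{4.2}$$
We also have $\partial_td\mu=(\bar R-R)d\mu$ and $|R|\le Cw$. By (3.1), $\|F\|_2\le C\|w\|_2$.

The constant $S>2$ will be fixed in Step 4. Let $[0,T_1)\subset[0,T')$ be the maximal interval on which (H) holds and $\|w\|_2\le\sqrt\varepsilon$. We improve these bounds strictly on $[0,T_1)$. Constants $C,c$ may depend on $S$, and $\varepsilon$ is small in terms of $S$.

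**Step 2: decay.** By (4.1) and Lemma 2(a),
$$\frac d{dt}\|a\|_2^2\le-\|\nabla a\|_2^2+C\|w\|_2\|a\|_4^2\le-\tfrac14\|\nabla a\|_2^2-2c\|a\|_2^2.$$
Also $\|w\|_2\le C(\|\nabla a\|_2+\|a\|_4^2)\le C\|\nabla a\|_2$. Since $\|a(0)\|_2^2\le C\varepsilon$, we obtain
$$\int_0^{T_1}e^{2ct}\|w\|_2^2\,dt\le C\varepsilon,\qquad\int_0^{T_1}\|w\|_2\,dt\le C\sqrt\varepsilon.\tag{4.3}$$
The volume bound follows from $(\log\mathrm{Vol})'=-\bar R$.

For $p=2,4$, (4.2) and (H) give
$$\frac d{dt}\|w\|_p^p\le-2\|\nabla w^{p/2}\|_2^2+C\|w\|_2\|w^{p/2}\|_4^2\le C\|w\|_2\|w\|_p^p.$$
By (4.3),
$$\|w(t)\|_p\le2\|w(0)\|_p\qquad(p=2,4).\tag{4.4}$$
In particular, $\|w\|_2\le\sqrt\varepsilon/2$.

**Step 3: the first eigenvalue.** The function $\lambda_1(t)$ is locally Lipschitz. At a time where it is differentiable, a normalized eigenfunction $u$ gives
$$\lambda_1'=\int\Big(2\,\mathrm{Ric}(\nabla u,\nabla u)+(\bar R-R)(|\nabla u|^2-\lambda_1u^2)\Big)d\mu.$$
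Bochner's formula gives $\|\nabla^2u\|_2^2\le\lambda_1^2+C\|w\|_2\|\nabla u\|_4^2$. So $\|\nabla u\|_4^2\le C\lambda_1^2$ by Lemma 2(a). Also $\lambda_1\|u\|_4^2\le C\lambda_1^2$ by (H). Hence $|(1/\lambda_1)'|\le C\|w\|_2$, and (4.3) gives $\lambda_1\ge\frac34$.

**Step 4: the Sobolev constant.** In this step $C_0$ denotes constants independent of $S$. Put $L=S^{2/3}$. Fix $t_1<T_1$ and $\tau\in(0,1]$, and set
$$t_0=\max(0,t_1-L),\qquad s=t_1-t_0+\tau\le L+1.$$
For $\|u\|_2=1$ write $\mathrm{Ent}(u)=\int u^2\log u^2\,d\mu$. We claim that at time $t_0$,
$$\mathrm{Ent}(u)\le s\|\nabla u\|_2^2+2\log\frac{L+1}s+C_0.\tag{4.5}$$

If $t_0=0$, this follows from Jensen's inequality:
$$\mathrm{Ent}(u)\le2\log\|u\|_4^2\le2\log(2+2\|\nabla u\|_2^2).$$
If $t_0>0$, then $s\ge L$, and (H) gives
$$\|u\|_3\le1+\|u-\bar u\|_2^{1/3}\|u-\bar u\|_4^{2/3}\le1+2\sqrt L\,\|\nabla u\|_2.$$
Thus $\mathrm{Ent}(u)\le6\log\|u\|_3\le L\|\nabla u\|_2^2+C_0$. This proves (4.5).

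Up to an additive constant, Perelman's entropy is
$$\boldsymbol\mu(g,s)=\inf_{\|u\|_2=1}\Big\{s\int(4|\nabla u|^2+Ru^2)\,d\mu-\mathrm{Ent}(u)\Big\}-2\log s+\log\mathrm{Vol}.$$
His monotonicity theorem [P] gives $\boldsymbol\mu(g(t_1),\tau)\ge\boldsymbol\mu(g(t_0),s)$. At both times, for small $\varepsilon$,
$$\Big|\int Ru^2d\mu\Big|\le C_0S\sqrt\varepsilon\,(1+\|\nabla u\|_2^2)\le\frac{1+\|\nabla u\|_2^2}{L+1}.$$
Using (4.5) and the volume bound, we get at time $t_1$
$$\mathrm{Ent}(u)\le5\tau\|\nabla u\|_2^2+2\log\frac{L+1}\tau+C_0.$$
Taking $\tau=(1+\|\nabla u\|_2^2)^{-1}$ gives
$$\mathrm{Ent}(u)\le2\log\big(C_0L(1+\|\nabla u\|_2^2)\big).$$

This entropy–energy inequality implies the Sobolev inequality with the same constant, up to an absolute factor [BGL, §6.2]. So the Sobolev inequality in (H) holds at $t_1$ with constant $C_0S^{2/3}$. Fix $S$ so large that $C_0S^{2/3}\le S/2$.

All the bounds defining $T_1$ have been improved. By continuity, $T_1=T'$.

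**Step 5: pointwise bounds.** Fix $t_*\in(0,T')$. By (4.4), both the potential $Cw$ in (4.2) and $\bar R-R$ are bounded in $L^4$, uniformly in time. As $4>\dim M/2$, parabolic Moser iteration with (H) applies. With (4.3) it gives, for $t\ge t_*$,
$$\sup_Mw(t)\le C(g)\Big(\int_{t-t_*}^t\|w\|_2^2\Big)^{1/2}\le C(g)e^{-ct}.$$
Thus $a$ is bounded, so $T'=T$. Take $\gamma=c/2$. ∎

## 5. The full curvature stays bounded

In this section $t\in[t_*,T)$. Constants may depend on the initial metric, but not on $t$. Norms are now taken with respect to $dV$, which changes them by bounded factors.

We have
$$cs^4\le\mathrm{Vol}\,B_t(x,s)\le Cs^4\qquad(0<s\le1).\tag{5.1}$$
The lower bound is a standard consequence of the Sobolev inequality. The upper bound is Zhang's non-inflating theorem [Z, Thm. 1.1 and its proof], applied on $[t-t_*,t]$. Its constant depends only on the length of that interval, a bound for $|R|$, and the Sobolev constants at its initial time. Since the total volume is bounded, the upper bound holds for all $s$.

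### Harmonic forms

**Lemma 4.** *If $\omega\in\mathcal H^+_{g(t)}$ and $\|\omega\|_2=1$, then $c\le|\omega|\le C$ and $|\nabla\omega|\le C$.*

*Proof.* Since $A$ is bounded, (3.2) and Moser iteration give $|\omega|\le C$. Also $\|\nabla\omega\|_2\le C$.

Write $\nabla\omega=\sum\beta_i\otimes\sigma_i$, where $\beta=(\beta_i)$ is a triple of 1-forms, and put $y=(1+|\beta|^2)^{1/2}$. Both $\nabla^*\nabla\omega$ and the self-dual part of $d^\nabla\nabla\omega=F\omega$ have the form $A*\omega$. Since $a$ is bounded,
$$|d^*\beta|+|d^+\beta|\le Cy.$$
Next, $\mathrm{Ric}=\sigma*(da+a\wedge a)$ and $\nabla\sigma=\sigma a$. So $\mathrm{Ric}=\operatorname{div}U+V$, with bounded tensors $U=\sigma*a$ and $V=\sigma*a*a$.

For $q\ge2$, put $\psi=y^{q-2}\beta$. Then
$$\langle\nabla\beta,\nabla\psi\rangle\ge y^{q-2}|\nabla\beta|^2,\qquad|\nabla\psi|\le qy^{q-2}|\nabla\beta|.$$
Apply the second formula in (3.2) to $\beta$, pair with $\psi$, and integrate by parts, including in the term $\operatorname{div}U$. This gives
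$$\int y^{q-2}|\nabla\beta|^2\le Cq\int y^{q-1}|\nabla\beta|+C\int y^q.$$
Hence $\|\nabla y^{q/2}\|_2^2\le Cq^4\|y\|_q^q$. Moser iteration gives $y\le C\|y\|_2\le C$.

Finally, suppose $|\omega(x)|=m\le1$. Then $|\omega|\le Cm$ on $B(x,m)$. By (5.1) and Lemma 2(b), $cm^{-4}\le\int|\omega|^{-8}\le C$. ∎

### The speed of a period

For $\Sigma\in H_2(M;\mathbb Z)$, let $\eta(t)$ be its harmonic Poincaré dual. For an orthonormal basis $\omega_i$ of $\mathcal H^+_{g(t)}$, define
$$p(\Sigma,t)=\|\eta^+(t)\|_2=\Big(\sum_i\Big(\int_\Sigma\omega_i\Big)^2\Big)^{1/2}.$$

**Lemma 5.** *Let $0<r\le\frac12$. Suppose that at time $t$ the Poincaré dual of $\Sigma$ has a smooth closed representative $\theta$, supported in $B_t(x,Kr)$, with $\|\theta\|_2\le K$. Then at that time*
$$\Big|\frac d{dt}p^2\Big|\le C_K\,e^{-\gamma t}\,p\;r^2|\log r|.$$

*Proof.* **Step 1: reduction to an $L^1$ bound.** The form $\eta(t)$ depends smoothly on $t$. Its time derivative is exact, hence orthogonal to $\eta$. Also $\|\eta^+\|_2^2-\|\eta^-\|_2^2=\Sigma\cdot\Sigma$ is constant. The $L^2$ norm on 2-forms is conformally invariant, and $\mathrm{Ric}^\circ$ interchanges $\Lambda^+$ and $\Lambda^-$. Therefore
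$$\frac d{dt}p^2=\frac12\frac d{dt}\|\eta\|_2^2=c_0\int\langle B\eta^+,\eta^-\rangle\,dV$$
for a universal constant $c_0$.

Write $\eta^+=\sum f_i\sigma_i$. Lemma 4 gives $|f_i|+|df_i|\le Cp$. The structure equation gives $(A+B)\sigma_i=db_i+q_i$, with $|b_i|\le C|a|$ and $|q_i|\le C|a|^2$. Since $\eta^-$ is closed and anti-self-dual,
$$\int\langle B\eta^+,\eta^-\rangle\,dV=-\sum_i\int f_i(db_i+q_i)\wedge\eta^-=\sum_i\int(df_i\wedge b_i-f_iq_i)\wedge\eta^-.$$
Thus $|(p^2)'|\le Ce^{-\gamma t}p\,\|\eta\|_1$. It remains to prove
$$\|\eta\|_1\le Cr^2|\log r|,\tag{5.2}$$
where constants may now depend on $K$.

**Step 2: a potential.** By (5.1), $\|\theta\|_1\le Cr^2$. The form $\eta^+$ is the orthogonal projection of $\theta^+$ to $\mathcal H^+$, so Lemma 4 gives $|\eta^+|\le Cr^2$. Put $\phi=\theta^+-\eta^+$. Then $\phi\perp\mathcal H^+$, $\|\phi\|_2\le C$ and $\|\phi\|_1\le Cr^2$.

Solve $\Delta_Hu=\phi$ with $u\in\Omega^+$ and $u\perp\mathcal H^+$. Put $\alpha=2d^*u$, so that $d^+\alpha=\phi$. The form $\theta-\eta-d\alpha$ is exact and anti-self-dual, so it vanishes:
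$$\eta=\theta-d\alpha.$$

Kato's inequality, the bound on $A$, and Nash's heat kernel estimate give $\|e^{-s\Delta_H/2}\|_{L^1\to L^2}^2\le Cs^{-2}$ on $\Omega^+$ for $s\le1$. For $s\ge1$ we use the spectral gap in Lemma 2(a). By the spectral theorem,
$$\begin{aligned}\|u\|_2^2&=\int_0^\infty s\,\|e^{-s\Delta_H/2}\phi\|_2^2\,ds\\&\le C\int_0^{r^2}s\,ds+Cr^4\int_{r^2}^1\frac{ds}s+Cr^4\int_1^\infty se^{-cs}ds\ \le\ Cr^4|\log r|.\end{aligned}$$

**Step 3: weighted estimates.** Let $\rho=\min(1,r+d(x,\cdot))$. Then $|\nabla\rho|\le1$ and $\|\rho^2\theta\|_2+\|\rho^2\phi\|_2\le Cr^2$. Testing $\Delta_Hu=\phi$ against $\rho^2u$ and using (3.2) gives
$$\|\rho\alpha\|_2\le C\|\rho\nabla u\|_2\le C\big(\|u\|_2+\|\rho^2\phi\|_2\big).$$
By Stokes' theorem, $\|d(\rho^2\alpha)\|_2^2=2\|d^+(\rho^2\alpha)\|_2^2$. Hence
$$\|\rho^2d\alpha\|_2\le C\big(\|\rho^2\phi\|_2+\|\rho\alpha\|_2\big).$$
Together these give $\|\rho^2\eta\|_2\le Cr^2|\log r|^{1/2}$.

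Summing (5.1) over dyadic annuli gives $\|\rho^{-2}\|_2\le C|\log r|^{1/2}$. The Cauchy–Schwarz inequality now proves (5.2). ∎

### Bubbles

We use the following classification.

**ALE spaces** [BKN, Thm. 1.5], [Kr1], [Kr2]. *Let $X$ be a complete hyperkähler 4-manifold with Euclidean volume growth and $\int|\mathrm{Rm}|^2<\infty$. Let $\zeta(\Sigma)\in\mathbb R^3$ denote the periods of its three Kähler forms on a class $\Sigma$.*

* *$X$ is ALE and is diffeomorphic to the minimal resolution of $\mathbb C^2/\Gamma$ for a finite group $\Gamma\subset SU(2)$. The lattice $H_2(X;\mathbb Z)$ is even and negative definite. It has finitely many roots, that is, classes of square $-2$. It has at least one root unless $X$ is flat $\mathbb R^4$.*
* *Every root $\Sigma$ has $\zeta(\Sigma)\ne0$. It is represented by a compact effective divisor for the complex structure in the direction of $\zeta(\Sigma)$.*

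The last assertion comes from the description of $X$ as the minimal resolution of a deformation of $\mathbb C^2/\Gamma$. The roots with zero complex period are the roots of the lattice spanned by the exceptional curves; see [Kr1, §§3–4], [KM, Thm. 1], and also [Gu].

The divisor has area $|\zeta(\Sigma)|$. It is connected, because each connected component has positive area and therefore has square at most $-2$.

**Lemma 6.** *Suppose $t_k\ge t_*$, $r_k\to0$, and $|\mathrm{Rm}|\le r_k^{-2}$ on $M\times[0,t_k]$. For any points $x_k$, a subsequence of $(M,r_k^{-2}g(t_k),x_k)$ converges smoothly, preserving orientation, to a space $X$ as above, with $|\mathrm{Rm}|\le1$ and $\operatorname{inj}\ge c$. If $\Sigma\in H_2(X;\mathbb Z)$ has image $\Sigma_k$ under the embeddings defining the convergence, then*
$$c|\zeta(\Sigma)|\le\lim r_k^{-2}p(\Sigma_k,t_k)\le C|\zeta(\Sigma)|.\tag{5.3}$$
*The constants do not depend on the sequences.*

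*Proof.* Shi's estimates, (5.1) and the Cheeger–Gromov–Taylor injectivity radius estimate give a smooth complete limit. It has the stated bounds and Euclidean volume growth. By (3.1) and Proposition 3, the scale-invariant integral $\int|\mathrm{Rm}|^2dV$ is uniformly bounded.

The rescaled frames $r_k^{-2}\sigma(t_k)$ have covariant derivative $O(r_k)$. They subconverge to a parallel frame of $\Lambda^+X$, so $X$ is hyperkähler.

By Lemma 4, the forms $r_k^{-2}\omega_i(t_k)$ subconverge locally uniformly to parallel self-dual forms whose Gram matrix lies between $cI$ and $CI$. This gives (5.3). ∎

**Proposition 7.** $\sup_{M\times[0,T)}|\mathrm{Rm}|<\infty$.

*Proof.* Suppose not. The argument covers both $T<\infty$ and $T=\infty$.

**Step 1: choice of times.** For large $j$, let $T_j$ be the first time at which $\max|\mathrm{Rm}|=4^j$. For each fixed $k$,
$$\sum_j\int_{T_{j-k}}^{T_j}e^{-\gamma t}dt\le k/\gamma.$$
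Since $\sum1/j$ diverges, we can choose $j_k$ with $j_k-k\to\infty$ and $j_k\int_{T_{j_k-k}}^{T_{j_k}}e^{-\gamma t}dt\to0$. Put
$$r_k=2^{-j_k},\qquad s_k=T_{j_k-k},\qquad\tau_k=T_{j_k}.$$
Then $|\mathrm{Rm}|\le r_k^{-2}$ up to time $\tau_k$, and
$$|\log r_k|\int_{s_k}^{\tau_k}e^{-\gamma t}dt\to0.\tag{5.4}$$
At time $s_k$ we have $|\mathrm{Rm}|\le(2^kr_k)^{-2}$, and $2^kr_k\to0$. By (5.1),
$$\operatorname{inj}g(s_k)\ge c\,2^kr_k.\tag{5.5}$$

**Step 2: a small class.** Apply Lemma 6 at points of maximal curvature at the times $\tau_k$. The limit is not flat, so it has a root. After passing to a subsequence, its images $\Sigma_k\in H_2(M;\mathbb Z)$ satisfy $\Sigma_k^2=-2$.

Let $\ell_k(t)$ be the infimum of the radii of $g(t)$-balls containing an integral cycle that represents $\Sigma_k$. This function is continuous, because $g(t')$ and $g(t)$ are $(1+o(1))$-bi-Lipschitz as $t'\to t$. There are constants $K_0,Z_0$ with
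$$\ell_k(\tau_k)\le K_0r_k,\qquad p(\Sigma_k,\tau_k)\le Z_0r_k^2.\tag{5.6}$$
Balls of radius below the injectivity radius are contractible. So (5.5) gives $\ell_k(s_k)/r_k\to\infty$.

Fix $K>K_0$, to be chosen in Step 4. For large $k$, let $t_k$ be the last time in $[s_k,\tau_k]$ with $\ell_k(t_k)=Kr_k$. Then $\ell_k\le Kr_k$ on $[t_k,\tau_k]$.

**Step 3: the period barely changes.** We claim that there is $K'$ such that, for all large $k$ and all $t\in[t_k,\tau_k]$, the class $\Sigma_k$ satisfies the hypothesis of Lemma 5 with $r=r_k$ and constant $K'$.

Otherwise there are a subsequence and times $t_k'\in[t_k,\tau_k]$ at which the hypothesis fails with constants tending to infinity. Apply Lemma 6 at these times, centred on balls of radius $(K+1)r_k$ that carry $\Sigma_k$. Choose a compact domain $U$ in the limit $X$ that is a deformation retract of $X$ and contains the ball of radius $K+2$ about the base point.

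For large $k$, $\Sigma_k$ is the image of an integral class in $U$. That class has square $-2$, so it is one of finitely many roots. Choose for each root a Poincaré dual form with compact support in the interior of $U$, and transplant these forms to $M$. The $L^2$ norm of a 2-form is scale invariant, so they satisfy the hypothesis with a fixed constant. This contradiction proves the claim.

Now integrate Lemma 5. By (5.4) and (5.6), for large $k$,
$$p(\Sigma_k,t_k)\le Z_0r_k^2+C_{K'}r_k^2|\log r_k|\int_{s_k}^{\tau_k}e^{-\gamma t}dt\le(Z_0+1)r_k^2.\tag{5.7}$$

**Step 4: the contradiction.** Apply Lemma 6 at the times $t_k$, centred on balls of radius $(K+1)r_k$ that carry $\Sigma_k$. As in Step 3, along a subsequence $\Sigma_k$ is the image of a fixed root $\Sigma$ of the limit $X$.

By (5.3) and (5.7), $|\zeta(\Sigma)|\le C(Z_0+1)$, with $C$ independent of $K$. So $\Sigma$ is represented by a connected holomorphic curve of area at most $C(Z_0+1)$.

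Since $|\mathrm{Rm}|\le1$ and $\operatorname{inj}\ge c$ on $X$, the monotonicity formula gives a definite amount of area in each ball of a fixed radius centred on the curve. The curve therefore lies in a ball of radius $K_1$, with $K_1$ independent of $K$.

Transplanting the curve to $M$ gives $\ell_k(t_k)\le(K_1+1)r_k$ for large $k$. If we choose $K>\max(K_0,K_1+1)$, this contradicts $\ell_k(t_k)=Kr_k$. ∎

## 6. Proofs of Theorem B and Corollary C

*Proof of Theorem B.* By Proposition 7, $T=\infty$. Shi's estimates and (5.1) give uniform bounds on all derivatives of curvature and a uniform lower bound on the injectivity radius.

By (3.1) and Proposition 3, $\|F\|_2\le Ce^{-\gamma t}$. Integrating by parts $m$ times gives $\|\nabla^m\mathrm{Ric}\|_2^2\le C_m\|\mathrm{Ric}\|_2$. Sobolev embedding then yields
$$\sup_M|\nabla^m\mathrm{Ric}|\le C_me^{-\gamma t/2}\qquad\text{for every }m.$$
Integrating the flow equation, $g(t)$ converges at this rate in every $C^m$ to a smooth metric $g_\infty$.

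The limit has $F=0$. By (3.2), its three self-dual harmonic forms are parallel, so it is hyperkähler. A closed hyperkähler 4-manifold with $b_1=0$ is a K3 surface. Undoing the scaling gives the stated rate. ∎

*Proof of Corollary C.* We use Gallot's inequality [Ga]: if a closed 4-manifold has $\operatorname{diam}\le D$ and $\mathrm{Ric}\ge-D^{-2}$, then $\mathcal S\le CD^2$ with $C$ universal.

(1) Gallot's inequality for $g_0$ and the bi-Lipschitz bound give $\mathcal S(g)\le C(\Lambda)\operatorname{diam}(g_0)^2$. The difference of the two Levi-Civita connections has the form $g^{-1}*\nabla g$. Since $\mathrm{Ric}_{g_0}=0$,
$$|\mathrm{Ric}_g|\le C(\Lambda)\big(|\nabla^2g|+|\nabla g|^2\big).$$
Integration by parts gives $\|\nabla g\|_4^2\le C\|g\|_\infty\|\nabla^2g\|_2$. Hence $\mathcal S(g)\|\mathrm{Ric}_g\|_2\le C(\Lambda)\varepsilon(\Lambda)$, and Theorem B applies for small $\varepsilon(\Lambda)$.

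(2) The cover has Euler characteristic $24$, so its degree is at most $24$ and its diameter is at most $48\operatorname{diam}(g)$. By Gallot's inequality, the lifted metric satisfies the hypothesis of Theorem B when $\varepsilon'$ is small. By uniqueness, its Ricci flow is the lift of the flow on $M$. So the flow on $M$ is immortal and converges exponentially to a Ricci-flat metric. ∎
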